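\documentclass{amsart}
\usepackage{latexsym,amssymb}
\def\proof{\medskip\noindent{\sc Proof. }}
\def\EOP{\hfill$\Box$\medskip}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\F{{\mathbb F}}
\def\K{{\mathcal K}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qn}{Question}[section]
\newtheorem{rk}[thm]{Remark}

\begin{document}
\title{On acyclic monotone graph properties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1984, Kahn, Saks and Sturtevant proved Karp's evasiveness conjecture for
graphs on $p^k$ vertices by showing that no nontrivial monotone property of
such graphs has an $\F_p$-acyclic simplicial complex. This paper shows that,
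whichever field is chosen, the corresponding statement for general numbers of
vertices is false. For every finite set of primes there are infinitely many $n$
admitting a nontrivial monotone property of undirected $n$-vertex graphs whose
reduced homology is finite, with no torsion at those primes. The main tool is an
$S_n$-invariant discrete Morse function whose gradient paths carry out a
prescribed computation over $\Z S_n$.
\end{abstract}

\maketitle

\section{Introduction}

Discrete Morse theory \cite{Fo1} replaces a complex by a smaller complex of
critical cells, whose incidences are recorded by gradient paths. Hersh
\cite{He} studied how to control these paths so as to cancel critical cells and
bring the Morse numbers down toward the Betti numbers. A central open problem
about how far such cancellation can go is Karp's evasiveness conjecture. A
{\bf monotone graph property} is a set $\Delta$ of simple graphs on
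$[n]=\{1,\dots,n\}$ that is closed under relabelling vertices and deleting
edges. It is {\bf nontrivial} if it contains the empty graph but not the
complete graph, and we view it as a simplicial complex whose faces are edge
sets. Karp conjectured that any algorithm deciding a nontrivial monotone property
must examine all $\binom n2$ pairs in the worst case. A counterexample would
have a reduced discrete Morse function with no critical cells
\cite{KSS,Fo2}, so it would be acyclic over every field.

Kahn, Saks and Sturtevant \cite{KSS} settled the case $n=p^k$ by ruling out
$\F_p$-acyclicity, and they also settled $n=6$. Much later work, such as
\cite{AB,BBKN,En}, likewise begins from acyclicity and applies fixed point
theorems. The conjecture remains open (see \cite{Su}), so it is natural to ask
whether graph properties can be acyclic. Contractible vertex-transitive
complexes other than simplices do exist \cite{KSS,Lu}, but those examples are
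not graph properties. The closest earlier results that we know are the
$\Q$-acyclic properties on six vertices in Jonsson's book \cite{Jo}. We know of
no earlier infinite family over any field, and of no earlier example over $\F_2$.

We work with integers $n$ satisfying
\begin{equation}\label{hyp}
n\equiv 5 \pmod 6,\qquad \rad(n)\,q^a\le n^{2/5}\ \text{ for every prime power }
q^a \text{ dividing } n,
\end{equation}
where $\rad(n)$ is the product of the primes dividing $n$. An example is
$n=5\cdot 5005^j$ with $j$ large. Section \ref{main} proves the following.
\begin{enumerate}
\item For every sufficiently large $n$ satisfying \eqref{hyp}, there is a
nontrivial monotone graph property on $[n]$ whose only reduced integral
homology is a finite group in dimension $n-2$. This one property is
$\F_p$-acyclic for all primes $p\le n$ not dividing $n$.
\item Hence for every field $\F$ there are $\F$-acyclic nontrivial monotone
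graph properties on arbitrarily many vertices.
\end{enumerate}
Thus Karp's conjecture cannot be proved by ruling out acyclicity over a fixed
field, or over a fixed finite list of fields. We do not obtain a $\Z$-acyclic
property, and we do not decide the conjecture itself.

The construction starts from the complex of disconnected graphs and attaches
orbits of connected graphs to kill its homology. In outline this follows
Oliver's construction of group actions on acyclic complexes \cite{Ol}: correct
a character using cells with nontrivial stabilizers, and then attach free
orbits. The new difficulty is that the cells must be graphs, with the
boundaries that graphs have. Moreover, there are only exponentially many
isomorphism classes of trees, while an element of $\Z S_n$ has $n!$
coefficients. Section \ref{algebra} shows that suitable attaching maps can be
computed in $2^{o(n)}$ steps, using an explicit form of Klyachko's theorem
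\cite{Kl}. Section \ref{wires} realizes this computation by gradient paths
among trees and unicyclic graphs. Sections \ref{back}--\ref{blocks} prepare the
complex to which these are attached.

\section{Background}\label{back}

Throughout, $n=2h+1$ is sufficiently large and satisfies \eqref{hyp}, and
$G=S_n$.

\subsection{Complexes of connected graphs}
The {\bf level} of a connected graph is its number of independent cycles, so
trees have level 0 and unicyclic graphs have level 1. An {\bf ideal} is a
$G$-invariant set $R$ of connected graphs on $[n]$ that is closed under taking
connected spanning subgraphs. Together with all disconnected graphs, $R$ forms
a monotone graph property $\Delta(R)$. Write $H_*(R)$ for the homology of
$\Delta(R)$ relative to the disconnected graphs, graded by level. Thus $H_0(R)$
is generated by the oriented trees in $R$, with a relation $\partial U=0$ for
each unicyclic $U\in R$. Here an orientation is an ordering of the edges up to
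even permutations, and $\partial U$ is a signed sum of the spanning trees of $U$.

The disconnected graphs on $d$ vertices form a complex homotopy equivalent to a
wedge of $(d-1)!$ spheres of dimension $d-3$ (see \cite{BBLSW}). So the set of
all connected graphs on $d$ vertices has homology only at level 0, where it is
a free abelian group $M_d$ of rank $(d-1)!$. The exact sequence of a pair gives
the following.

\begin{lem}\label{les}
Suppose that $R$ has homology only at level $0$, and that $H_0(R)\to M_n$ is
onto with kernel $A$. Then the reduced homology of $\Delta(R)$ is $A$ in
dimension $n-2$ and is zero elsewhere.
\end{lem}

We build our acyclic matching along a filtration, one orbit at a time, as in
\cite[Lemma 4.1]{He}.

\begin{lem}\label{pair}
Let $R$ be an ideal and let $U$ be a unicyclic graph with exactly one spanning
tree $T$ outside $R$. If $\Aut(T)\subseteq\Aut(U)$, then adding the orbits of
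$T$ and $U$ to $R$ gives an ideal with the same homology.
\end{lem}

\proof
Every automorphism of $U$ fixes $T$, so $gT\leftrightarrow gU$ is a bijection
between the two orbits. Each of these pairs is an elementary expansion.
\EOP

We call this operation {\bf pairing} $T$ with $U$.

\subsection{Trees}
A graph is {\bf subcubic} if its degrees are at most 3. A {\bf pendant}
subgraph is one side of a bridge, rooted at the end of the bridge that it
contains. The {\bf branches} of a tree $T$ at a vertex $v$ are the components
of $T-v$, viewed as pendant subtrees. A pendant subtree counts as a path only if
its root is an endpoint. Since $n$ is odd, a tree on $[n]$ has a unique
{\bf centroid}, the vertex all of whose branches have at most $h$ vertices. The
{\bf total depth} of a rooted tree is the sum of the distances to its root.

If $T$ is rooted at $r$, let $e_v$ be the edge from $v$ to its parent, and give
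$T$ the orientation
\[ \omega(T,r)=\sgn(r,v_2,\dots,v_n)\; e_{v_2}\wedge\dots\wedge e_{v_n}. \]
This is independent of the listing $v_2,\dots,v_n$ of the other vertices, and
changes sign when $r$ moves to a neighbor. If $u$ has children $v,v'$, the graph
$T+vv'$ is a {\bf zip} of $T$ at $u$. In its other spanning trees $T',T''$, one
of $v,v'$ is a child of the other, so total depth increases. We have
\begin{equation}\label{zip}
\pm\partial(T+vv')=\omega(T,r)-\omega(T',r)-\omega(T'',r).
\end{equation}
Iterating, the class of $\omega(T,r)$ in $M_n$ is the sum of the classes of the
paths starting at $r$ that list every vertex before its children. So the
$(n-1)!$ paths starting at $r$ span $M_n$, and hence form a basis.

The same holds on any vertex set. To {\bf expand} a pendant subtree $S$ of an
oriented tree, replace $S$ by the combination of paths starting at its root
that has the same class as $S$. This does not change the class of any subtree
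containing $S$.

\section{An acyclic matching on spiders}\label{spiders}

This section constructs an ideal whose homology is a free $\Z G$-module of rank
one mapping onto $M_n$.

A {\bf spider} is a tree with at most three leaves. We record it by its leg
lengths $(a,b,c)$, where $a+b+c=n-1$; if one length is zero, the spider is a
path. If $U$ is a subcubic unicyclic graph whose cycle is a triangle, its
{\bf weights} are the sizes of the three components left by deleting the
edges of the triangle. Let $U(x,y,z)$ be a triangle with pendant paths having
weights $x,y,z$. Its spanning trees are the spiders $(x-1,y,z)$, $(x,y-1,z)$
and $(x,y,z-1)$.

\begin{defn}
Weights $x\le y\le z$ are {\bf exceptional} if $z=y+1$ or
$(x,y,z)=(1,h-1,h+1)$. Let $R_{sp}$ consist of all spiders and all graphs
$U(x,y,z)$ with nonexceptional weights. Put $B=H_0(R_{sp})$.
\end{defn}

Weights are nonexceptional if $z\ge h+2$, and also if $x=3$, since $y+z$ is
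then even.

\begin{lem}\label{free}
The ideal $R_{sp}$ has homology only at level $0$, and $B$ is the free
$\Z G$-module generated by a spider $X$ with legs $(1,h-1,h)$.
\end{lem}

\proof
Start from the orbit of $X$, which is free. Pair the path with $U(1,h,h)$,
whose other spanning trees are copies of $X$. Next take the remaining spiders
with $1\le a\le b<c$ in order of decreasing $c$, and pair each with
$U(a,b,c+1)$. Finally, a spider $(a,c,c)$ with $1\le a\le c$ has $a\le c-2$,
because $n\equiv2\pmod 3$. Pair it with $U(a+1,c,c)$, whose other spanning
trees have legs $(a+1,c-1,c)$. In each case the added edge is invariant under
the automorphisms of the tree, and each nonexceptional triple is used once.
\EOP

For an oriented subcubic tree $T$, expand all the branches at the centroid, and
let $f(T)\in B$ be the class of the resulting combination of spiders. Then $T$
and $f(T)$ have the same image in $M_n$. Expanding a pendant subtree with at
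most $h$ vertices does not change $f$, since such a subtree lies in a branch at
the centroid. If $T$ is a spider, then $f(T)$ is the class of $T$: either there
is nothing to expand, or the longest leg exceeds $h$ and the expansion uses only
triangles with largest weight at least $h+2$.

Call a subcubic unicyclic graph $U$ {\bf flat} if $f(\partial U)=0$.

\begin{lem}\label{flat}
A subcubic unicyclic graph is flat if its cycle lies in a pendant subgraph with
at most $h$ vertices, or if its cycle is a triangle with nonexceptional weights.
\end{lem}

\proof
In the first case, expansion on the vertex set of that subgraph sends
$\partial U$ to zero. This covers triangles with largest weight at least $h+2$.
For any other triangle, the three subtrees hanging from it have at most $h$
vertices each. Expanding them turns $\partial U$ into a signed sum of translates
of $\partial U(x,y,z)$, and these vanish in $B$.
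\EOP

\section{Flags and blocks}\label{blocks}

This section introduces marker subtrees that keep different parts of the
construction apart. It then defines the symmetric pieces that correct the
character of $M_n$.

\subsection{Flags}
In a pendant subtree, a {\bf spur of height $s$} is a leaf with one sibling, such
that the subtree rooted at the sibling has $s$ vertices. Given a stretch of
path, let $v$ be a vertex on it whose subtree has $s\ge2$ vertices, and join $v$
to its grandparent. We call the result the {\bf triangle at height $s$}. Its
three spanning trees have, respectively, no spur, a spur of height $s$, and a
spur of height $s-1$. The heights of spurs elsewhere are the same in all three.

Put $w=\lfloor n^{0.1}\rfloor$, $k=\lceil n^{0.45}\rceil$ and $L=10w(k+1)$.

\begin{defn}
An {\bf address} is a vector $a\in[w]^k$. Its first $40$ coordinates are its
{\bf counter} and the others are its {\bf label}. The {\bf flag} with address
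$a$ is the rooted tree on $L$ vertices consisting of a path with spurs of heights
$10iw+a_i$ for $1\le i\le k$, and one more spur of height $2$, called the
{\bf trigger}.
\end{defn}

A {\bf cube} is a set of labels of the form $\prod_i\{4j_i+1,4j_i+2\}$, with
$0\le j_i<\lfloor w/4\rfloor$. There are more than $8^k$ cubes. Lowering one
coordinate of a label in a cube by 1 never gives a label in another cube.

\subsection{Blocks}
Let $n=dm$ with $1<d\le n^{2/5}$. Then $d\ge5$, both $d$ and $m$ are odd, and
$m>2L$. Choose a cube, and call its lowest corner a {\bf public} label. Labels
never chosen in this way are {\bf private}. Fix a rooted tree $Y_0$ on $[m]$
consisting of a path that ends in the flag with this public label and with
counter $(1,\dots,1)$. Consider the triangles at heights $L+10j$, for
$1\le j\le4$. A {\bf tooth} is obtained from $Y_0$ by putting at each of these
four sites either the triangle or one of its spanning trees, with at most one
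triangle in all. There are 81 teeth that are trees and 108 that are unicyclic.
As rooted graphs they are pairwise nonisomorphic and have no nontrivial
automorphisms.

Place teeth $Y_1,\dots,Y_d$ on the rows of $[d]\times[m]$, and join their roots
by any connected graph. The {\bf positive $d$-block} consists of all
relabellings of such graphs with $Y_1=\dots=Y_d=Y_0$. For the {\bf negative
$d$-block}, we require instead that $Y_1,\dots,Y_d$ be contained in a single
unicyclic tooth. Blocks are ideals. Blocks using different cubes are disjoint
from each other and from $R_{sp}$. The {\bf generators} of a block are those of
its trees on $[d]\times[m]$ in which the roots are joined by the path
$1,2,\dots,d$. There are at most $108\cdot3^d$ of them, and they are subcubic.

\begin{lem}\label{blockhom}
A $d$-block has homology only at level $0$. There it equals
$\Ind_{S_d}^G(M_d\otimes W)$, where $S_d$ permutes the rows and $W$ is a free
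abelian group, and it is spanned over $\Z G$ by the generators. For a positive
block, $W=\Z$. For a negative block, $W$ has the class
\[ -27\,[\Z]+108\,[\Z\{\text{nonconstant binary words of length } d\}] \]
in the Grothendieck group of $S_d$-lattices.
\end{lem}

\proof
The teeth, with their roots removed, are exactly the pendant subgraphs on $m-1$
vertices. So an isomorphism between two of our graphs on $[d]\times[m]$ merely
permutes the rows. The chain complex of the block is therefore induced from the
tensor product of the complex of connected graphs on $[d]$ with the complex of
allowed tuples of teeth. Let $W$ be the homology of the latter. Permuting
trees on $[m]$ introduces no signs, since $m-1$ is even.

It remains to compute $W$ for a negative block. The 81 constant tuples of trees
form a subcomplex. Two unicyclic teeth share at most one spanning tree, so the
quotient is a direct sum over the 108 unicyclic teeth $Y$. The connected
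spanning subgraphs of $Y$ have homology $\Z^2$, at level 0, and the three
spanning trees have classes $x$, $y$ and $x+y$ for a basis $x,y$. The vectors
$x^{\otimes d}$, $y^{\otimes d}$ and $(x+y)^{\otimes d}$ span a direct summand
of rank 3 in $(\Z^2)^{\otimes d}$. So $W$ is free and lies at level 0, and its
class is $81[\Z]+108([(\Z^2)^{\otimes d}]-3[\Z])$.
\EOP

\section{Short programs for the attaching maps}\label{algebra}

This section chooses blocks so that the homology to be killed is free modulo
$p$. It then finds a basis, after stabilization, that can be computed in few
steps.

A {\bf program} in a module over a group ring of $G$ starts from given elements.
At each step it adds two earlier elements, or multiplies one by a scalar or by a
group element. It is {\bf short} if it has $2^{O(n^{0.41})}$ inputs and steps. A
homomorphism between based free modules is short if one short program produces
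the images of all the basis elements from the basis of the target. Lengths add
under composition and direct sum. We present projective modules as images of
short idempotents, and call a map between them short if it is the restriction of
a short map. Write $P\approx Q$ if there are mutually inverse short maps between
$P$ and $Q$.

Fix a prime $p\le n$ not dividing $n$, and let $\Bbbk$ be the algebraic closure
of $\F_p$. All our bounds are uniform in $p$.

\subsection{The module $M_n$}
Let $\Theta$ be the free abelian group on the words $\langle u\rangle$ that list
$[n]$, with $g\langle u\rangle=\sgn(g)\langle gu\rangle$. It is free of rank one
over $\Z G$. Let $\iota:\Theta\to B$ send a word to its path, oriented by
$\omega$ from the first letter. The proof of Lemma \ref{free} writes a path as a
signed sum of two translates of $X$, so $\iota$ is short. Let $\pi:B\to M_n$ be
the natural surjection, with kernel $K$. For $x\in[n]$, let
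$\Phi_x:M_n\to\Theta$ express a class in terms of the words starting with $x$.
Then $\Phi=\sum_x\Phi_x$ is equivariant, and $\pi\iota\Phi=n$. Let $F$ be the
free $\Z G$-module on representatives $U$ of the orbits of graphs $U(x,y,z)$,
and define $\kappa:F\to K$ by $\kappa(U)=f(\partial U)$.

\begin{lem}\label{split}
The map $\Phi\pi$ is short, and there is a short map $\eta:B\to F$ with
$\kappa\eta=n-\iota\Phi\pi$.
\end{lem}

\proof
Consider spiders rooted at a leaf, together with paths rooted anywhere. These
fall into $O(n^2)$ isomorphism types. Relation \eqref{zip} expresses each one,
unless it is a path rooted at an end, through two others of larger total depth
and the boundary of some $U(x,y,z)$. A program of length $O(n^2)$ therefore
computes, for one representative of every type, both its expansion in $\Theta$
and an element of $F$ whose image under $\kappa$ is the difference between the
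tree and its expansion.

Applied to $X$ rooted at a leaf, this gives short maps $\theta:B\to\Theta$ and
$\xi:B\to F$ with $1=\iota\theta+\kappa\xi$. Applied to a path with each of its
$n$ roots, it shows that $\Psi=\Phi\pi\iota$ is short, and gives a short map
$\xi':\Theta\to F$ with $n\iota=\iota\Psi+\kappa\xi'$. Hence
$\Phi\pi=\Psi\theta$, and we take $\eta=n\xi+\xi'\theta$.
\EOP

Modulo $p$, the short idempotent $e=\iota\Phi\pi/n$ thus presents $M_n$, while
$1-e$ presents $K$, and $\eta/n$ restricts to a section of $\kappa$ on $K$.

Let $C\subseteq G$ be generated by an $n$-cycle. A character $\chi$ of $C$ gives
an idempotent $e_\chi\in\Bbbk C$, which presents $\Ind_C^G\chi$. The isomorphism
in the next lemma is Klyachko's theorem \cite{Kl}. We give a proof in order to
see that it is short, using the standard factorization of the $q$-deformed
Dynkin operator (compare \cite{BBG}).

\begin{lem}\label{klyachko}
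We have $M_n\otimes\Bbbk\approx\Ind_C^G\chi$ for a faithful character $\chi$.
\end{lem}

\proof
Let $\zeta$ be a primitive $n$-th root of unity, let $\rho$ move the last letter
of a word to the front, and put $\epsilon=\frac1n\sum_{j=0}^{n-1}\zeta^j\rho^j$.
Since $n$-cycles are even, the image $\Theta_\zeta$ of $\epsilon$ is induced from
a faithful character of $C$. Reroot each rotation of a word $xu$ at $x$, and
expand. This gives $\pi\iota(n\epsilon\langle xu\rangle)=\pi\iota\langle
x\,D(u)\rangle$, where
\[ D(u)=\sum_{u=\beta\alpha}(-\zeta)^{|\alpha|}\,
(\text{sum of the shuffles of $\beta$ with the reversal of $\alpha$}). \]
Sorting the terms by the source of their first letter yields
\[ D(u_1\cdots u_j)=u_1D(u_2\cdots u_j)-\zeta\,u_jD(u_1\cdots u_{j-1}). \]
So $D$, acting on the last $n-1$ positions of a word, is a product of the
operators $1-\zeta\gamma_j$ for $1\le j<n$, where $\gamma_j$ rotates the last
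$j$ letters. Each factor has the inverse
$(1-\zeta^j)^{-1}\sum_{i<j}(\zeta\gamma_j)^i$, so $D^{-1}$ is short. Now
$\pi\iota\, n\epsilon D^{-1}\Phi_x=1$ for every $x$, so $\epsilon D^{-1}\Phi$ is
a right inverse of $\pi\iota:\Theta_\zeta\to M_n\otimes\Bbbk$. Both spaces have
dimension $(n-1)!$, and both maps are short by Lemma \ref{split}.
\EOP

\subsection{Choice of blocks}
The {\bf type} of a $\Bbbk C$-module is the formal sum of the symbols $[j]$,
where $j$ runs over the orders of its characters. Characters of equal order are
conjugate under the normalizer of $C$ in $G$, so modules $V,V'$ of equal type
satisfy $\Ind_C^GV\approx\Ind_C^GV'$. For $d\mid n$, let $\lambda_d$ be the type
of the module induced to $C$ from a faithful character of its subgroup $C_d$ of
order $d$. Thus $\lambda_1$ is the type of $\Bbbk C$. If $\rad(n)\mid d$, then
every extension of a faithful character of $C_d$ is faithful, so
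\begin{equation}\label{multiple}
\lambda_d=(n/d)\,[n].
\end{equation}

\begin{prop}\label{choice}
There is a collection of $2^{O(n^{0.4})}$ disjoint blocks and an integer
$c\ge0$, both independent of $p$, with the following property. If $E$ is the
homology of the union of the blocks, then $E\otimes\F_p$ is presented by a short
idempotent on the free module on their generators, and
$E\otimes\Bbbk\approx\Ind_C^GV$ with $V$ of type $[n]+c\lambda_1$.
\end{prop}

\proof
Consider one $d$-block. Since $p\nmid d$, the analogue of $\Phi$ shows that
$M_d\otimes\F_p$ is projective over $\F_pS_d$. So is $M_d\otimes W\otimes\F_p$,
which therefore splits off the free $\F_pS_d$-module on the generators. After a
conjugation, $C_d$ is generated by a $d$-cycle in $S_d$. The isomorphism in
Lemma \ref{klyachko}, with $d$ in place of $n$, gives
\[ M_d\otimes W\otimes\Bbbk\cong\Ind_{C_d}^{S_d}(\chi\otimes W) \]
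for a faithful character $\chi$ of $C_d$. All these maps are matrices of size
$2^{O(d)}$ whose entries have at most $d!$ terms, so they are short. Decompose
$\chi\otimes W$ into characters and induce to $C$. By Lemma \ref{blockhom}, a
positive block has type $\lambda_d$. A negative block has type $-27\lambda_d$
plus a sum of at most $108\cdot2^d$ types $\lambda_{d'}$, with each $d'$ a proper
divisor of $d$.

It follows by induction on $d$ that at most $2^{10d}$ blocks suffice to obtain
$-\lambda_d$ modulo multiples of $\lambda_1$. Indeed, take one negative and 26
positive $d$-blocks, and then cancel each $\lambda_{d'}$ with $d'>1$.

For each prime $q\mid n$, let $q^a$ be its exact power in $n$, and put
$d_q=\rad(n)q^{a-1}$. This is a divisor of $n$, and is at most $n^{2/5}$. Since
$q\nmid n/d_q$, the numbers $n/d_q$ have no common factor. Choose integers $b_q$
with $|b_q|\le n^2$ and $\sum b_q\,n/d_q=1$. By \eqref{multiple},
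$\sum b_q\lambda_{d_q}=[n]$, and we can obtain this type modulo $\lambda_1$ from
blocks, giving each block its own cube. The coefficient $c$ is the multiplicity
of the trivial character, so it is nonnegative.
\EOP

Let $R_0$ be the union of $R_{sp}$ with these blocks, and let $\K$ be the kernel
of $H_0(R_0)=B\oplus E\to M_n$. It is an extension of $E$ by $K$. Call the
following elements of $\K$ its {\bf inputs}: the elements $\kappa(U)$ for the
representatives $U$ with exceptional weights, and the elements $T-f(T)$ for the
generators $T$ of the blocks.

\begin{prop}\label{program}
There is an integer $t$ and a short program over $\Z$, starting from the inputs
and the standard basis of $(\Z G)^t$, that produces elements
$z_1,\dots,z_s\in\K\oplus(\Z G)^t$ forming an $\F_pG$-basis modulo $p$ for every
prime $p\le n$ not dividing $n$.
\end{prop}

\proof
First fix $p$, and put $\Lambda=\F_pG$ and $P=(K\oplus E)\otimes\F_p$. The
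sections found above give a short map from $P$ to the free $\Lambda$-module on
the inputs. Its composite with evaluation in $\K\otimes\F_p$ is the identity on
the submodule given by $K$ and on the quotient given by $E$, so it is an
isomorphism. We therefore seek a short isomorphism
$\Lambda^s\to P\oplus\Lambda^t$.

Put $P'=P\oplus\Lambda$ and $r=c+2$. Write
$\Bbbk G=\Theta_\zeta\oplus\Theta'$, where $\Theta'$ is induced from a module of
type $\lambda_1-[n]$. Lemma \ref{klyachko} and Proposition \ref{choice} give,
over $\Bbbk$,
\[ P'\approx(K\oplus M_n)\oplus(E\oplus\Theta')\approx
\Bbbk G\oplus(\Bbbk G)^{c+1}=(\Bbbk G)^r. \]

We descend to $\F_p$ by a variant of the Noether--Deuring argument. In the
programs for this isomorphism and its inverse, replace each scalar by a new
indeterminate, and compose with the idempotent presenting $P'$. The determinants
of the resulting maps, as linear maps between spaces of dimension $r\,n!$, are
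nonzero polynomials over $\F_p$ of degree at most
$2^{O(n^{0.41})}n!<2^{n^2}$. So each has a nonzero value over $\F_{p^j}$ whenever
$j\ge n^2$. Restriction of scalars from $\F_{p^j}$ multiplies the length of a
program by $O(j^2)$. With $a=n^2$, we obtain short isomorphisms over $\F_p$
\[ \Lambda^{r(a+1)}\longrightarrow (P')^{a+1}=P'\oplus(P')^a\longrightarrow
P'\oplus\Lambda^{ra}. \]
Thus $s=r(a+1)$ and $t=ra+1$, independently of $p$. Finally, lift the programs
for the various $p$ to $\Z$, and combine their outputs by the Chinese remainder
theorem. All the integer scalars are less than $n!$.
\EOP

By repeated doubling, we may assume that this program uses only addition and
multiplication by elements $\pm g$, with $g\in G$.

\section{Realizing programs by gradient paths}\label{wires}

This section enlarges $R_0$ until each $z_i$ is carried by a single tree. For an
oriented subcubic tree $T$ in an ideal $R\supseteq R_0$, put
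\[ \delta(T)=[T]-f(T)\in H_0(R). \]
This lies in the kernel of the map to $M_n$. If $U\in R$ is flat, the values of
$\delta$ on its spanning trees have signed sum zero. So if $\delta$ vanishes on
all but two of them, then $U$ passes a value from one of these to the other.

\subsection{Trees on which $\delta$ vanishes}
A subcubic tree is {\bf good} if any two isomorphic branches at a common vertex
are paths. A {\bf stem} with address $a$ is a pendant subtree that agrees with the
flag of address $a$, except that its {\bf tail}, the subtree with $10w+a_1$
vertices beside the lowest address spur, may be arbitrary. The stem is {\bf live}
unless its tail is a path, or a path with a spur of height 1. A tree is
{\bf dead} if it has no live stems, or if its live stems all carry the public
label of a single $d$-block and there are fewer than $d$ of them. The dead trees
in $R_0$ are exactly the spiders.

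\begin{lem}\label{dead}
All good dead trees can be added to $R_0$ by pairing. In the resulting ideal
$R_1$, they satisfy $\delta=0$.
\end{lem}

\proof
Let $T$ be good and dead but not a spider, and root it at its centroid. Descend
from the root, each time entering a child subtree that is not a path and that has
largest total depth among such child subtrees. We stop at a vertex $u$, other
than the root, with two child subtrees, both paths. Let $U$ be the zip at $u$. It
is flat by Lemma \ref{flat}. Since $T$ is good, its automorphisms only permute
sibling paths, so they preserve $U$.

Let $T'$ be another spanning tree of $U$. It is subcubic and has the same
centroid. Each subtree that we entered keeps its size and gains total depth, so
it is not isomorphic to a sibling unless that sibling is a path. Thus $T'$ is
good. Now take a live stem $S$ of $T'$. The subtree of $T'$ rooted at $u$ has at
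most one branching vertex, so it is either disjoint from $S$ or contained in the
tail of $S$. Hence $T$ has a stem on the same vertices with the same address.
That stem is live, because zipping a path with a spur of height 1 gives only
paths. So $T'$ is dead.

We may therefore pair each orbit of trees $T$ with such a zip, in order of
decreasing total depth. Flatness gives $\delta(T)=0$ by induction.
\EOP

\subsection{Moves}
A {\bf move} from an oriented tree $T$ to an oriented tree $T'$ is a flat graph
$U$ such that $\pm\partial U$ is $T-T'$ plus other trees. We call these other
trees its {\bf waste}.

The trees added from now on have a distinguished pendant subtree on $L$ vertices,
the {\bf active end}. This is a flag with a private label, possibly with one spur
missing or with the height of its trigger changed. With one exception, noted in
Section \ref{runs}, they have the following properties.
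\begin{enumerate}
\item[(A1)] The tree is subcubic, and no other pendant subtree is isomorphic to
the active end.
\item[(A2)] When the tree is rooted at the root of its active end, sibling
subtrees either have different sizes or are both paths.
\item[(A3)] The live stems other than the active end, if any, carry the public
label of one $d$-block, and there are fewer than $d$ of them.
\end{enumerate}
Properties (A1) and (A2) imply that the tree is good. The trees $T'$ reached by
moves will always have siblings of different sizes, and hence no nontrivial
automorphisms.

A waste tree whose active end is not a live stem is dead, and so lies in $R_1$.
If its active end is a flag, we {\bf discard} it by pairing it with the triangle
at height 2 in that flag. The other two spanning trees of this triangle are good
and dead, so a discarded tree has $\delta=0$. To perform a move, discard its waste
where necessary and then pair $T'$ with $U$. Then $\delta(T')=\delta(T)$. This
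requires that $T'$ and the discarded trees lie in distinct orbits not yet present,
which we arrange in Section \ref{runs}.

An {\bf outer move} is one that leaves the active flag unchanged and whose
spanning trees are pairwise nonisomorphic. For a triangle, the latter condition
holds if the two weights away from the flag differ, since the three trees then
have different total depths when rooted at the flag. A {\bf standard tree} is a
path with a flag at one end. Its {\bf head} is the labelled flag together with the
adjacent vertex of the path.

\begin{lem}\label{permute}
Any two oriented standard trees with the same head are joined by $O(n^2)$ outer
moves.
\end{lem}

\proof
List the vertices outside the flag as $x_{L+1},\dots,x_n$, in order along the
path. It suffices to reverse the orientation, and to transpose positions $j,j+1$
for each $L+2\le j<n$, in boundedly many moves.

If $\partial U=\sum\epsilon_iT_i$ for a triangle, then $U$ is a move from $T_i$ to
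$-\epsilon_i\epsilon_jT_j$. Going once around the three spanning trees of a
triangle with weights $(1,5,n-6)$ therefore reverses the orientation.

For $j\le n-3$, use the triangle $x_{j-1}x_jx_{j+1}$ to make $x_j$ a leaf at
$x_{j+1}$, and then use $x_jx_{j+1}x_{j+2}$ to insert it after $x_{j+1}$. The
weights are $(1,j-1,n-j)$ and $(1,j,n-j-1)$, so these are outer moves unless
$h-1\le j\le h+2$.

To cross the middle, pull three vertices near position $h-30$ into a side leg, by
triangles with smallest weights 1, 2 and 3. Slide this leg 60 steps along the
path by triangles with smallest weight 3, and reinsert it by reversing the first
procedure. All these weights are nonexceptional. The effect is to shift the
positions within 20 of $h$ by three. Conjugation by the square of this permutation
supplies the four missing transpositions.

At the far end, call the last six vertices $v_5,v_4,x,v_3,v_2,v_1$. Make $x$ a
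leaf at $v_3$, then add $v_1v_5$ and delete $v_3v_4$, and finally insert the leaf
$v_4$ between $v_5$ and $v_1$. The middle step uses a pentagon, which is flat by
Lemma \ref{flat}. Its five spanning trees have, respectively, a spur of height 2,
a spur of height 4, a spur of height 1, two spurs, and legs of lengths 2 and 3. So
it is an outer move. The three steps reverse the last four vertices, and
conjugation by this reversal supplies the remaining transpositions.
\EOP

\begin{lem}\label{straighten}
The following can be changed into standard trees by $O(n^2)$ outer moves:
\begin{enumerate}
\item a spider with legs $a<b<c$, whose longest leg ends in the active flag;
\item a generator of a block, with the flag in its first tooth replaced by the
active flag.
\end{enumerate}
\end{lem}

\proof
In (1), the length of a leg means its number of vertices. If the legs are
$(1,h-1,h)$, use the triangle with weights $(1,h,h)$ to reach a path. Otherwise, if
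$a>0$, use the triangle with weights $(a,b,c+1)$ to reach $(a-1,b,c+1)$, and repeat.

In (2), first remove the spurs outside the active flag, beginning with the
triggers. A spur of height $s$ is removed by the triangle at height $s$. This
leaves a path with side legs of length $m-1$ at the roots $2,\dots,d-1$. Absorb
all but the middle leg, working from the two ends inward, as follows. If a leg is
attached at $u$, let $v$ be the neighbor of $u$ toward the nearer end. Join $v$ to
the first vertex of the leg and delete $uv$. This shortens the leg by one. The
three weights are distinct, and the weight at $u$ is at least
$(d+1)m/2+1\ge h+2$. We are left with legs $(m-1,c,c)$, where
$c=(d-1)m/2\ge2m$. The triangle with weights $(m,c,c)$ leads to $(m,c-1,c)$ with
the flag on the longest leg, and (1) applies.
\EOP

\subsection{Runs and wires}\label{runs}
A {\bf step} changes one coordinate of the active address by 1, using the triangle
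at the appropriate height. Its waste lacks a spur, and so is dead. Steps commute
with outer moves, including their effect on orientations, because they act on
disjoint sets of edges.

A {\bf run} keeps the label fixed and follows a self-avoiding path
$c_0,c_1,\dots,c_{n^3}$ in the grid $[w]^{40}$ of counters. After each step it
makes at most one outer move, and it makes none at $c_0$. So a run can perform any
sequence of at most $n^3$ outer moves, each at a different address. Since
$(w-1)^{38}>n^3$, such a path starts from every counter in $\{1,2\}^{40}$. From
$c^*=(2,2,1,\dots,1)$ there are four such paths meeting only at $c^*$: change one
of the first two coordinates by $\pm1$, and then move in the other 38.

To {\bf plant} a flag at the free end of a standard tree, create its spurs one at a
time by outer moves, using the triangle at height $s$ for the spur of height $s$.
Create the trigger last, at the final counter of the run. The resulting tree has
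two private flags. It is the one exception to (A3), and it is never waste. Now
declare the new flag active, and remove the old trigger by the triangle at height
2. A new run then begins, whose first outer moves remove the other old spurs. The
waste of each of the two moves involving a trigger has just one live stem. We
always take the old and new labels from different cubes.

Suppose that $T$ is a standard tree, or a tree as in Lemma \ref{straighten}. Let
$T^*$ be any oriented tree with counter $c^*$ and a label from another cube, which
is standard or is one outer move from a standard tree. A {\bf wire} from $T$ to
$T^*$ consists of three runs.
\begin{enumerate}
\item Keeping the label of $T$, reach a standard tree. Arrange that its last $L+1$
vertices avoid the head of $T^*$, and plant there a flag with a label from an
unused cube.
\item With this flag active, rearrange the other vertices and plant a flag with
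the label of $T^*$. Choose its vertices and its neighbor so that the steps of the
third run will turn them into the head of $T^*$.
\item Follow one of the four counter paths backward to $c^*$. On the way, remove the
old spurs and adjust the remaining vertices and the orientation, so as to arrive
at $T^*$ on the last step.
\end{enumerate}
These rearrangements are possible by Lemma \ref{permute}. After the wire is added,
$\delta(T^*)=\delta(T)$. Since $T^*$ may be replaced by any $\pm gT^*$, a wire can
also multiply by any element $\pm g$.

Properties (A2) and (A3) can be read from the descriptions of the moves. For (A1),
observe that no other pendant subtree on $L$ vertices has all the label spurs of the
active flag. Any such subtree with more than two spurs comes from another flag by
removing spurs and lowering at most one spur by 1. That flag has a label from a
different cube, or else has the lowest label of the same cube.

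\subsection{Assembling the program}

\begin{prop}\label{realize}
Let $z_1,\dots,z_s$ be as in Proposition \ref{program}. There is an ideal
$R\supseteq R_0$, obtained by adding trees and unicyclic graphs, which has no
homology above level $1$ and fits into an exact sequence
\[ 0\to H_1(R)\to(\Z G)^s\xrightarrow{(z_1,\dots,z_s)}
H_0(R_0)\oplus(\Z G)^t\to H_0(R)\to0. \]
The summand $(\Z G)^t$ maps to zero in $M_n$.
\end{prop}

\proof
Start from $R_1$. We first create trees carrying the inputs, each of which will be
the start of one wire.

{\bf Inputs from blocks.} Choose a Hamiltonian path in the cube of a block,
starting at its public label. This path has $2^{k-40}-1$ steps, which exceeds the
number of generators. From the $i$-th generator $T$, take $i$ steps along this path
in the flag of the first tooth. The waste is dead, and it satisfies (A1) because
the first tooth is the only one lacking an address spur. We reach a tree as in
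Lemma \ref{straighten}(2), on which $\delta$ equals the input $T-f(T)$. Different
generators stop at different labels.

{\bf Inputs from exceptional triangles.} Let $U=U(x,y,z)$ have exceptional weights
$x\le y\le z$, and consider the last $L$ vertices of its longest pendant path. The
triangle at height $s$ expresses a stretch without a spur as a signed sum of those
with spurs of heights $s$ and $s-1$. Use this to create a trigger of height 2 or 3
and a counter in $\{1,2\}^{40}$. For each of the resulting $2^{41}$ terms, choose an
unused cube and create the label spurs in the same way. We have now written the
class of the path on these $L$ vertices as a signed sum of $2^{k+1}$ rooted trees
$\tau$ with distinct private labels. If $U_\tau$ is $U$ with this path replaced by
$\tau$, then
\[ \kappa(U)=\sum_\tau\pm f(\partial U_\tau). \]

Here $x<y$, because $n\equiv2\pmod3$, so the spanning trees of $U_\tau$ are pairwise
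nonisomorphic. Let $T_\tau$ be the one with legs $(x-1,y,z)$. Discard the other two.
If the trigger has height 3, this means first discarding the corresponding tree with
trigger of height 2, and then pairing with the triangle at height 3. Now pair $T_\tau$
with $U_\tau$. The relation $\partial U_\tau=0$ gives
$\delta(T_\tau)=\pm f(\partial U_\tau)$. If necessary, lower the trigger of $T_\tau$
to height 2 by one move, whose waste is dead. The result is standard, or is as in
Lemma \ref{straighten}(1).

{\bf Gates.} Precede the program of Proposition \ref{program} by the summations
giving the elements $\kappa(U)$, and insert copies so that every value is used at most
twice. Assign to each value $z$ a {\bf gate}, which is a standard tree with counter
$c^*$ and a label from a cube of its own. We add the gates in order, so that $\delta$
takes the value $z$ on the gate of $z$.
\begin{itemize}
\item If $z$ is a basis element of $(\Z G)^t$, add the orbit of its gate without
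pairing it. Its $\delta$-value generates a new free summand of $H_0$, mapping to zero
in $M_n$.
\item If $z=\pm gz'$, where $z'$ is carried by an earlier gate or by an input tree, use
one wire.
\item If $z=z'+z''$, add to the gate a triangle at height 5 at its free end. Lead wires
carrying $z'$ and $z''$ to the other two spanning trees of this flat graph, with
suitable orientations, and pair the gate with it.
\end{itemize}
At most two wires enter a gate and at most two leave it, and we give them different
counter paths. Altogether we use at most $2^{k+O(n^{0.41})}<8^k$ cubes.

{\bf No orbit is added twice.} Every tree added to $R_1$ has a live stem with a private
label, so it does not lie in $R_1$. It suffices to compare trees having a live stem with
the same private address. By our allocation of labels and counter paths, the trees with
a given address are among one of the following:
\begin{enumerate}
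\item the spanning trees of one outer move, or of one triangle used for addition, or
else a single tree;
\item the spanning trees of one $U_\tau$, and their versions with lowered trigger;
\item the trees coming from different generators of one block, at one label of its
Hamiltonian path and with counter $(1,\dots,1)$.
\end{enumerate}
A tree with two private flags occurs in (1) for both of its addresses, but is added
once. In each case the trees are pairwise nonisomorphic. In (3), this is because they
have different sequences of teeth, read from the active end. So every pairing above
satisfies Lemma \ref{pair}, and the ideal obtained has homology
$H_0(R_0)\oplus(\Z G)^t$, at level 0.

{\bf Outputs.} We may assume that $z_1,\dots,z_s$ have distinct gates. For each of
these gates, add the orbit of the triangle at height 2 in its flag. These are $s$ new
free orbits at level 1. They are flat and their other spanning trees are good and dead,
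so their boundaries have the classes $\pm z_i$. The exact sequence follows.
\EOP

\section{Acyclic graph properties}\label{main}

\begin{thm}\label{acyclic}
For every sufficiently large $n$ satisfying \eqref{hyp}, there is a nontrivial monotone
graph property $\Delta$ on $[n]$ such that $\widetilde H_j(\Delta;\Z)=0$ for
$j\ne n-2$, while $\widetilde H_{n-2}(\Delta;\Z)$ is finite. Every prime factor of the
order of this group either divides $n$ or exceeds $n$.
\end{thm}

\proof
Take $\Delta=\Delta(R)$, with $R$ as in Proposition \ref{realize}. It contains the
empty graph. It does not contain the complete graph, since every graph in $R$ has a
leaf. The map $(\Z G)^s\to\K\oplus(\Z G)^t$ given by the $z_i$ is a map of finitely
generated free abelian groups. It is bijective modulo every prime $p\le n$ not
dividing $n$, and 2 is such a prime. So it is injective, and its cokernel $A$ is finite
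of order prime to all these $p$. Hence $R$ has homology only at level 0, and
$H_0(R)\to M_n$ is onto with kernel $A$. Now apply Lemma \ref{les}.
\EOP

\begin{cor}
For every positive integer $N$, there are infinitely many $n$ admitting a nontrivial
monotone graph property on $[n]$ whose reduced integral homology is finite of order
prime to $N$. In particular, over every field there are acyclic nontrivial monotone
graph properties on arbitrarily many vertices.
\end{cor}

\proof
Choose three primes congruent to 5 modulo 6 that do not divide $N$. Let $n$ be a large
product of powers of these primes, with the three powers within a bounded factor of one
another and with the sum of the exponents odd. Then $n\equiv5\pmod6$, and each prime
power is $O(n^{1/3})$, so \eqref{hyp} holds. Apply Theorem \ref{acyclic} with $n\ge N$,
and then the universal coefficient theorem.
\EOP

\begin{rk}
{\rm
Two steps keep the argument from giving $\Z$-acyclicity. Section \ref{algebra} divides by
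$n$, and so gives no information at the primes dividing $n$. The specialization in
Proposition \ref{program} makes a determinant nonzero modulo finitely many primes, but
does not make it $\pm1$. The construction of Section \ref{wires} is valid over $\Z$.
}
\end{rk}

\begin{qn}
Is there a nontrivial monotone property of undirected graphs that is $\Z$-acyclic, or one
that has a reduced discrete Morse function with no critical cells?
\end{qn}

\begin{thebibliography}{99}

\bibitem{AB} A. Angel and J. Borja, The evasiveness conjecture and graphs on $2p$
vertices, arXiv:1603.04412.

\bibitem{BBKN} L. Babai, A. Banerjee, R. Kulkarni and V. Naik, Evasiveness and the
distribution of prime numbers, Proc. STACS 2010, 71--82; arXiv:1001.4829.

\bibitem{BBLSW} E. Babson, A. Bj\"orner, S. Linusson, J. Shareshian and V. Welker,
Complexes of not $i$-connected graphs, Topology 38 (1999), 271--299.

\bibitem{BBG} F. Bergeron, N. Bergeron and A. M. Garsia, Idempotents for the free Lie
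algebra and $q$-enumeration, in: Invariant Theory and Tableaux, IMA Vol. Math. Appl. 19,
Springer, 1990, 166--190.

\bibitem{En} A. Engstr\"om, Transitive graphs in counterexamples to Karp's conjecture,
arXiv:math/0512421.

\bibitem{Fo1} R. Forman, Morse theory for cell complexes, Adv. Math. 134 (1998), 90--145.

\bibitem{Fo2} R. Forman, Morse theory and evasiveness, Combinatorica 20 (2000), 489--504.

\bibitem{He} P. Hersh, On optimizing discrete Morse functions, Adv. in Appl. Math. 35
(2005), 294--322.

\bibitem{Jo} J. Jonsson, Simplicial Complexes of Graphs, Lecture Notes in Math. 1928,
Springer, 2008.

\bibitem{KSS} J. Kahn, M. Saks and D. Sturtevant, A topological approach to evasiveness,
Combinatorica 4 (1984), 297--306.

\bibitem{Kl} A. A. Klyachko, Lie elements in a tensor algebra, Sib. Mat. Zh. 15 (1974),
1296--1304.

\bibitem{Lu} F. H. Lutz, Examples of $\Z$-acyclic and contractible vertex-homogeneous
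simplicial complexes, Discrete Comput. Geom. 27 (2002), 137--154.

\bibitem{Ol} R. Oliver, Fixed-point sets of group actions on finite acyclic complexes,
Comment. Math. Helv. 50 (1975), 155--177.

\bibitem{Su} X. Sun, An $\Omega(n^{3/2})$ randomized query lower bound for monotone graph
properties, arXiv:2612.06110.

\end{thebibliography}
\end{document}
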